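\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,palatino}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\E}{\mathbb E}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\title{On Thin Perfect Matchings up to Constant Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the thin matching conjecture of Anari, Charikar and Ramakrishnan. For every fractional perfect matching $x$, bipartite or not, there is a perfect matching $M$ on the same vertices with
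\[ |M\cap\delta(S)|\le O(1)\cdot x(\delta(S))\qquad\text{for every cut }S. \]
The best previous factor, due to Haqi and Oveis Gharan, was $O(\log n\log\log n)$. When $M$ must lie in the support of $x$, we improve their $O(n\log n)$ to the optimal $O(n)$.

The proof combines the recent strong thin tree theorem, used as a black box, with a new discrepancy bound for cuts. The same two ingredients show that the edges of any $k$-edge-connected graph can be split so that each part has a $\frac12\pm O(k^{-1/8})$ share of every cut.
\end{abstract}

\section{Introduction}

A \emph{fractional perfect matching} of a graph $G=(V,E)$ is a convex combination $x$ of its perfect matchings. A set $M$ of pairs of vertices is \emph{$\alpha$-thin} with respect to $x$ if
\[ |M\cap\delta(S)|\le\alpha\cdot x(\delta(S))\qquad\forall S\subseteq V, \]
where $\delta(S)$ consists of the pairs with exactly one endpoint in $S$.

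Thinness has mostly been studied for spanning trees. Anari and Oveis Gharan \cite{AO15} showed that a $k$-edge-connected graph has a $\operatorname{poly}(\log\log n)/k$-thin spanning tree, and a recent manuscript of OpenAI \cite{Ope26} gives the optimal $O(1/k)$. Anari, Charikar and Ramakrishnan \cite{ACR23} met the analogous question for matchings while derandomizing mechanisms in social choice.

\begin{conjecture}[Thin Matching Conjecture]\label{conj}
For every fractional perfect matching $x$ there is a perfect matching that is $O(1)$-thin with respect to $x$.
\end{conjecture}

They obtained thinness $O(n^2)$. Haqi and Oveis Gharan \cite{HO26} then separated two versions of the problem. If $M\subseteq\supp(x)$ is required, they proved an upper bound of $O(n\log n)$ and a lower bound of $n/2$ on $2n+2$ vertices. So the conjecture concerns the \emph{relaxed} version, where $M$ may use pairs outside the support. For that version they obtained $O(\log n\log\log n)$ from tree cut sparsifiers. To our knowledge these are the best bounds to date.

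\subsection{Our Contribution}

We determine the order of the optimal thinness in both versions. The support-constrained one has a short proof.

\begin{theorem}[Support-constrained thin matching]\label{thm:support}
Every fractional perfect matching $x$ on a vertex set $V$ has a $(|V|-1)$-thin perfect matching $M\subseteq\supp(x)$.
\end{theorem}

Our main result is Conjecture~\ref{conj}.

\begin{theorem}[Relaxed thin matching]\label{thm:main}
There is an absolute constant $C$ with the following property. For every fractional perfect matching $x$ of a graph $G=(V,E)$ there is a perfect matching $M\subseteq\binom V2$ such that
\[ |M\cap\delta(S)|\le C\cdot x(\delta(S))\qquad\forall S\subseteq V. \]
If $G$ is bipartite with sides $L,R$, we can take $M\subseteq L\times R$.
\end{theorem}

In the bipartite case, a set with $t$ more vertices in $L$ than in $R$ must be crossed $t$ times, and a spanning tree need not supply that many edges. We therefore need a sparse graph that approximates all cuts from below as well as from above. It comes from the next theorem.

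\begin{theorem}[Cut discrepancy]\label{thm:disc}
There is an absolute constant $C_0\ge1$ with the following property. Let $G=(V,E)$ be a multigraph, let $P$ be any Hamiltonian path of the complete graph on $V$, and let $0<\theta\le1$. Then there are signs $s\in\{\pm1\}^E$ such that
\[ \Big|\sum_{e\in E\cap\delta(S)}s_e\Big|\le\theta\,|E\cap\delta(S)|+C_0\theta^{-7}\,|P\cap\delta(S)|\qquad\forall S\subseteq V. \]
\end{theorem}

As a by-product we obtain the Proportional Splitting Hypothesis of Klein, Olver and Yeoh, and with it a weaker conjecture of DeVos \cite[Conjectures 1.3 and 1.4]{KOY26}.

\begin{corollary}\label{cor:split}
Every $k$-edge-connected multigraph $(V,E)$ has a set $F\subseteq E$ with $|F\cap\delta(S)|=\big(\frac12\pm O(k^{-1/8})\big)|E\cap\delta(S)|$ for all $S\subseteq V$.
\end{corollary}

\paragraph{Discussion.}
Theorem~\ref{thm:main} and Corollary~\ref{cor:split} use \cite{Ope26}; Theorems~\ref{thm:support} and~\ref{thm:disc} do not. Our thinness bound is linear in the thin tree constant. With \cite{AO15} in place of \cite{Ope26}, the same proof gives $\operatorname{poly}(\log\log n)$-thin matchings, which still improves on \cite{HO26}. The proof of Theorem~\ref{thm:main} is existential, and we leave a polynomial time construction open.

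\subsection{Proof Overview}

For Theorem~\ref{thm:support} we take a minimum cost perfect matching, with effective resistances as costs.

For Theorem~\ref{thm:main} we first split off edges until $x$ falls apart into $\Omega(1)$-edge-connected pieces, losing a constant factor in every cut. In each piece, a thin tree can be shortcut to a thin Hamiltonian path $P$. In the non-bipartite case we take every other edge of $P$. In the bipartite case we apply Theorem~\ref{thm:disc} repeatedly to round the piece to an integral graph with about the same cuts, and we read off the matching from a maximum flow.

To prove Theorem~\ref{thm:disc}, fix a distribution over cuts. It defines a metric in which $P$ is a curve. Where this curve is nearly straight, an edge of $G$ is close to a chord joining two points of a multiscale grid on the curve. We call this chord a \emph{proxy} for the edge. Proxies form few laminar families, so they can be signed by hand. The curve can fail to be straight only at few places and scales. Hence the remaining edges have small effective resistance in an inexpensive auxiliary graph, and a Kadison--Singer theorem signs them. Brouwer's theorem lets us pass from one distribution to all cuts at once.

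Several ideas are borrowed. Auxiliary matrices that are bounded only on cuts are from \cite{AO15}. Repeated halving by the theorem of Marcus, Spielman and Srivastava \cite{MSS15} appears in \cite{HO14}, and \cite{Ope26} combines it with a fixed point argument. The proof in \cite{Ope26} has to preserve a packing of trees and may discard the other edges. We have to account for every edge, which is the purpose of the proxies. Our count of non-straight places is a weak form of the analyst's traveling salesman theorem \cite{Jon90,Sch07}, and we prove it directly.

\subsection{Applications to the Metric Distortion Problem}

In ordinal metric matching, $n$ agents and $n$ items lie in an unknown metric space. A mechanism sees only each agent's ranking of the items by distance, and outputs a perfect matching. Its \emph{distortion} is the worst ratio of its expected cost to the optimal cost.

If all bipartite fractional perfect matchings on $2n$ vertices have $t$-thin perfect matchings, then any randomized mechanism of distortion $D$ yields a deterministic one of distortion $O(Dt\log n)$ \cite[Proposition 3]{ACR23}. So Theorem~\ref{thm:main} improves the bound $O(D\log^2n\log\log n)$ of \cite{HO26} as follows.

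\begin{corollary}
If some randomized mechanism has distortion $D$, then some deterministic mechanism has distortion $O(D\log n)$.
\end{corollary}

The mechanism of \cite{CHHHR26} has $D=O(n^{\log_43})$, so deterministic distortion $O(n^{\log_43}\log n)$ is achievable.

\section{Preliminaries}

A weighted graph on $V$ is a function $y:\binom V2\to\mathbb R_{\ge0}$. We write $y(F)=\sum_{e\in F}y_e$, and $y(A,B)$ for the weight between disjoint sets $A,B$. Multigraphs have no loops and are viewed as integer weighted graphs. A set $S$ \emph{splits} $Z$ if both $Z\cap S$ and $Z\setminus S$ are nonempty. For a pair $e=uv$ let $b_e=\one_u-\one_v$ and $\chi_e(S)=(b_e^\top\one_S)^2$, the indicator of $e\in\delta(S)$. All hidden constants are absolute.

\begin{theorem}[Thin trees \cite{Ope26}]\label{thm:tree}
There is a constant $\tau\ge1$ such that every $k$-edge-connected multigraph $G$ has a spanning tree $T$ with $T(\delta(S))\le(\tau/k)\,G(\delta(S))$ for all $S$.
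\end{theorem}

The earlier result of \cite{AO15} is the same statement with $\tau=\operatorname{poly}(\log\log n)$ for graphs on at most $n$ vertices.

\begin{lemma}[Thin paths]\label{lem:path}
If a weighted graph $y$ has minimum cut at least $\kappa>0$, then some Hamiltonian path $P$ of the complete graph satisfies $P(\delta(S))\le(4\tau/\kappa)\,y(\delta(S))$ for all $S$.
\end{lemma}

\begin{proof}
For large $N$ the multigraph $\lfloor Ny\rfloor$ has edge connectivity at least $N\kappa/2$. So it has a spanning tree $T$ with $T(\delta(S))\le(2\tau/\kappa)y(\delta(S))$. Shortcut an Euler tour of the doubled tree. This does not increase any cut.
\end{proof}

\begin{theorem}[Kyng, Luh and Song \cite{KLS20}]\label{thm:kls}
For any vectors $u_1,\dots,u_k$ there are signs $s_i$ with $\|\sum_is_iu_iu_i^\top\|\le4\|\sum_i(u_iu_i^\top)^2\|^{1/2}$.
\end{theorem}

Two pairs of integers $i<j$ and $i'<j'$ \emph{cross} if $i<i'<j<j'$ or $i'<i<j'<j$. The crossing graph of a family of pairs is a circle graph, since shared endpoints can be pulled apart without creating crossings. The coloring theorem for circle graphs therefore reads as follows.

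\begin{theorem}[Davies and McCarty \cite{DM21}]\label{thm:circle}
A finite family of pairs with at most $\omega$ pairwise crossing members can be partitioned into at most $7\omega^2$ families without crossings.
\end{theorem}

\begin{lemma}[Kiefer and Wolfowitz \cite{KW60}]\label{lem:design}
If finitely many vectors $v_f$ span a space of dimension $k$, there are weights $w_f\ge0$ of total $k$ such that $v_gv_g^\top\preceq\sum_fw_fv_fv_f^\top$ for every $g$.
\end{lemma}

\begin{proof}
Among weights of total $k$, maximize the determinant of $X=\sum_fw_fv_fv_f^\top$ on the span. The derivative of $\log\det$ in the direction $kv_gv_g^\top-X$ is $k\,v_g^\top X^{-1}v_g-k$. It is nonpositive, so $v_g^\top X^{-1}v_g\le1$.
\end{proof}

\section{Support-Constrained $O(n)$-Thin Matching}

\begin{proof}[Proof of Theorem~\ref{thm:support}]
Let $X=\sum_ex_eb_eb_e^\top$, and let $R_e=b_e^\top X^\dagger b_e$ for $e\in\supp(x)$. Then $\sum_ex_eR_e=\operatorname{rank}X\le|V|-1$. Since $x$ is an average of perfect matchings in its support, one of them, $M$, has $\sum_{e\in M}R_e\le|V|-1$. The Cauchy--Schwarz inequality gives $\chi_e(S)\le R_e\,\one_S^\top X\one_S=R_e\,x(\delta(S))$. Now sum over $e\in M$.
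\end{proof}

\section{$O(1)$ Relaxed Thin Matching}

This section derives Theorem~\ref{thm:main} and Corollary~\ref{cor:split} from Theorem~\ref{thm:disc}. In the bipartite case, a matching always means a matching between $L$ and $R$. Following \cite{HO26}, let $\Delta(A)=\big||A\cap L|-|A\cap R|\big|$ in the bipartite case, and $\Delta(A)=|A|\bmod2$ otherwise. Every perfect matching crosses $A$ at least $\Delta(A)$ times. So every fractional perfect matching $z$ satisfies
\begin{equation}\label{eq:Delta}
z(\delta(A))\ge\Delta(A).
\end{equation}

\begin{lemma}[Decomposition]\label{lem:decomp}
For every fractional perfect matching $x$ there is a partition of $V$ into sets $Z$, and a weighted graph $y_Z$ on each of them, such that:
\begin{enumerate}
\item[(i)] $\Delta(Z)=0$, and $y_Z$ has minimum cut at least $0.15$;
\item[(ii)] $\Delta(A)\le6\,y_Z(\delta(A))$ for all $A\subseteq Z$;
\item[(iii)] $\sum_Zy_Z(\delta(S))\le6\,x(\delta(S))$ for all $S\subseteq V$.
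\end{enumerate}
\end{lemma}

\begin{proof}
We maintain a set $W$ and an average $z$ of perfect matchings of $W$, starting from $V$ and $x$. While $W\ne\emptyset$, choose an inclusion-minimal nonempty $K\subseteq W$ with $z(\delta(K))<1/2$. Such a set exists because $z(\delta(W))=0$. We cut $K$ into pieces and remove it from $W$.

For $A\subseteq K$ put $\mu(A)=z(A,K\setminus A)$ and $a(A)=z(A,W\setminus K)$. By the choice of $K$,
\begin{equation}\label{eq:minimal}
a(K)<1/2,\qquad\mu(A)+a(A)\ge1/2\quad\text{for }\emptyset\ne A\subsetneq K.
\end{equation}
Adding the inequalities for $A$ and $K\setminus A$ gives $\mu(A)>1/4$.

\emph{The pieces.} Call $\emptyset\ne A\subsetneq K$ \emph{light} if $\mu(A)<0.3$. Then $K\setminus A$ is also light, and $a(A)>0.2$. In particular, no three light sets are pairwise disjoint. Also, two light sets $A,B$ cannot divide $K$ into four nonempty regions. Indeed, summing \eqref{eq:minimal} over the regions would give $2\le2\mu(A)+2\mu(B)+a(K)<1.7$.

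Suppose light sets exist, and let $A_1$ be a minimal one. By the last observation, every light set or its complement contains $A_1$. If two light sets $B,B'\supseteq A_1$ were incomparable, then $B\cup B'=K$, and $A_1,K\setminus B,K\setminus B'$ would be pairwise disjoint. So the light sets containing $A_1$ form a chain $A_1\subsetneq\dots\subsetneq A_k$. The pieces are $A_1,A_2\setminus A_1,\dots,K\setminus A_k$. If there is no light set, $K$ is the only piece. In both cases no light set splits a piece. Let $y_Z$ be the restriction of $z$ to the pairs inside the piece $Z$.

Every piece has $z(\delta(Z))<0.7$. This is clear if $Z=K$. For the first and last pieces, $\mu(Z)<0.3$ and $a(Z)<0.5-0.2$. For the others, $\mu(Z)<0.6$ and $a(Z)<0.5-0.4$. Hence $\Delta(Z)=0$ by \eqref{eq:Delta}. For $\emptyset\ne A\subsetneq Z$, \eqref{eq:minimal} gives
\[ 2z(A,Z\setminus A)=z(\delta(A))+z(\delta(Z\setminus A))-z(\delta(Z))>0.3. \]
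It follows that $\Delta(A)\le z(\delta(A))\le z(A,Z\setminus A)+0.7\le6z(A,Z\setminus A)$. This proves (i) and (ii).

\emph{Removing $K$.} In each matching of the average $z$, delete the edges that meet $K$. Since $\Delta(K)=0$, the exposed vertices of $W\setminus K$ can be matched among themselves, and we do so arbitrarily. Let $z'$ be the resulting average. The new edges have total weight $a(K)/2<1/4$. We claim that
\begin{equation}\label{eq:drop}
z'(\delta(S))+\frac16\sum_{Z\subseteq K}y_Z(\delta(S))\le z(\delta(S))\qquad\forall S\subseteq V.
\end{equation}
If $S$ does not split $K$, the sum is zero, and a new edge crosses $S$ only if one of the two edges it replaces did. If $S$ splits $K$, then $z(\delta(S))-z'(\delta(S))\ge\mu(S\cap K)-1/4>0$, which suffices when $S$ splits no piece. If $S$ splits a piece, then $\mu(S\cap K)\ge0.3$, and so
\[ \mu(S\cap K)-\frac14\ge\frac16\mu(S\cap K)\ge\frac16\sum_{Z\subseteq K}y_Z(\delta(S)). \]
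Summing \eqref{eq:drop} over all steps proves (iii).
\end{proof}

\begin{proposition}[Two-sided rounding]\label{prop:round}
For every weighted graph $y$ and Hamiltonian path $P$ on the same vertices, there is a multigraph $H$ with
\[ y(\delta(S))\le H(\delta(S))\le O(1)\cdot\big(y(\delta(S))+P(\delta(S))\big)\qquad\forall S. \]
\end{proposition}

\begin{proof}
Fix an absolute constant $i_0$ with $\sum_{i>i_0}C_02^{-i/8}\le1/2$. For a large $J>i_0$, let $y^{(J)}$ be $y$ rounded up to multiples of $2^{-J}$. Choose $J$ so that the total weight added is at most $1$.

For $i=J,\dots,i_0+1$, apply Theorem~\ref{thm:disc} to the multigraph $2^iy^{(i)}$ with $\theta=2^{-i/8}$. Give weight $2^{-(i-1)}$ to each edge of positive sign, delete the others, and call the result $y^{(i-1)}$.

Fix a nontrivial cut $S$ and put $c_i=(y^{(i)}+P)(\delta(S))$. Then
\[ |c_{i-1}-c_i|\le\theta\,y^{(i)}(\delta(S))+2^{-i}C_0\theta^{-7}P(\delta(S))\le C_02^{-i/8}c_i. \]
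Hence $c_J/2\le c_{i_0}\le2c_J$. Since $P(\delta(S))\ge1$, we also have $y(\delta(S))\le c_J\le(y+2P)(\delta(S))$. So $H=2^{i_0+1}(y^{(i_0)}+P)$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:decomp}. By (iii), it suffices to find a perfect matching of each piece $Z$ that is $O(\tau)$-thin with respect to $y_Z$. By (i) and Lemma~\ref{lem:path}, $Z$ has a Hamiltonian path $P$ that is $O(\tau)$-thin with respect to $y_Z$. In the non-bipartite case $|Z|$ is even, and $P$ contains a perfect matching.

In the bipartite case, apply Proposition~\ref{prop:round} to $6y_Z$ and $P$. The resulting multigraph $H$ is $O(\tau)$-thin with respect to $y_Z$. By (ii), $H(\delta(A))\ge\Delta(A)$ for all $A\subseteq Z$. This is the cut condition for routing a unit of supply at each vertex of $L\cap Z$ to a unit of demand at each vertex of $R\cap Z$. By the integral max-flow min-cut theorem, $H$ contains edge-disjoint paths joining $L\cap Z$ bijectively to $R\cap Z$. Match the two ends of each path. A matched pair crosses $S$ only if its path does, so at most $H(\delta(S))$ pairs cross $S$.
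\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:split}]
Apply Theorem~\ref{thm:disc} with $\theta=k^{-1/8}$ and the path of Lemma~\ref{lem:path}. Let $F$ be the set of positive edges.
\end{proof}

\section{Cut Discrepancy Relative to a Path}

It remains to prove Theorem~\ref{thm:disc}. We may assume that $E\ne\emptyset$, that $V=\{0,\dots,m\}$, and that $P$ visits the vertices in this order. Let $\cS$ be the family of nonempty proper subsets of $V$. Fix a power of two $\eps\le1/128$. We will find signs with discrepancy
\begin{equation}\label{eq:goal}
O(\eps^{1/2})\,G(\delta(S))+O(\eps^{-7/2})\,P(\delta(S)).
\end{equation}
The theorem follows by taking $\eps$ to be a sufficiently small constant times $\theta^2$.

\subsection{Grids and Proxies}

Let $\lambda$ be a probability distribution on $\cS$. Extend each $\one_S$ to $[0,m]$ by linear interpolation, and define the pseudometric
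\[ d(s,t)=\E_{S\sim\lambda}|\one_S(s)-\one_S(t)|\qquad(s,t\in[0,m]). \]
Distances and diameters refer to $d$, while $|I|$ is the ordinary length of an interval $I$. The $d$-length of the curve $[0,m]$ is $\Lambda=\E_\lambda P(\delta(S))\ge1$. For a vertex $u$, the function $d(u,\cdot)$ is affine between consecutive integers. Consequently,
\begin{equation}\label{eq:nearest}
d(u,i)\le2d(u,t)\quad\text{if $i$ is an integer nearest to $t$.}
\end{equation}

The \emph{size} of a closed interval $I$ is
\[ \sigma(I)=\diam I+\frac{\eps|I|}{m|E|}. \]
It is jointly continuous in $\lambda$ and the endpoints of $I$, and strictly increasing under inclusion. So a nondegenerate interval has a unique point that divides it into two intervals of equal size. This point depends continuously on $\lambda$ and the endpoints. Each of the two parts has at least half the size of the whole.

Bisect $[0,m]$ recursively in this way. We obtain intervals $I_w$ and their \emph{split points} $z_w$, indexed by binary strings $w$. For each fixed $w$ they depend continuously on $\lambda$. For $0<\rho<\sigma([0,m])$ define the \emph{grid}
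\[ \Gamma(\rho)=\{0,m\}\cup\{z_w:\sigma(I_w)>\rho\}. \]
The grid is finite. Indeed, intervals of size more than $\rho/2$ have ordinary length bounded below by some $c>0$, so bisecting an interval of size more than $\rho$ shortens it by at least $c$. The intervals between consecutive grid points are called \emph{cells}. Their sizes lie in $(\rho/2,\rho]$.

\begin{definition}[Proxy]\label{def:proxy}
Let $e\in E$ have length $\ell=d(e)>1/|E|$. A pair of vertices $ij$ is a \emph{proxy} for $e$ if, for some ordering $(u,v)$ of the endpoints of $e$, there are split points $a,b\in\Gamma(\eps\ell)$ such that:
\begin{enumerate}
\item[(P1)] $|i-a|<1$, $|j-b|<1$, and $d(u,i)+d(v,j)<10\eps\ell$;
\item[(P2)] $a$ lies strictly between $u$ and $b$, and $d(u,a),\,d(v,b)<10\eps\ell$;
\item[(P3)] whenever the interval between $u$ and $b$ is cut into at most $8/\eps$ intervals, their total size is less than $(1+10\eps)\ell$.
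\end{enumerate}
We call $(a,b)$ a \emph{witness}. Edges of length at most $1/|E|$ have no proxy.
\end{definition}

All these conditions are strict, and the maximum total size in (P3) is continuous in $\lambda$ and $b$. Keeping the strings that index $a$ and $b$ fixed, we see that the set of $\lambda$ for which $ij$ is a proxy for $e$ is open. By (P1), $i\ne j$ and
\begin{equation}\label{eq:proxyerr}
\E_\lambda|\chi_e(S)-\chi_{ij}(S)|\le d(u,i)+d(v,j)<10\eps\,d(e).
\end{equation}

\begin{lemma}[Structure of proxies]\label{lem:proxies}
For any fixed $\lambda$, each edge has at most $10^5$ proxies. The proxies of all edges together can be partitioned into $O(\eps^{-2})$ families without crossings.
\end{lemma}

\begin{proof}
Fix $e$ and an ordering $(u,v)$. Consider the witnesses to the right of $u$, and let $b'$ be the largest second coordinate among them. Let $(a,b)$ be any of these witnesses. Any $60$ consecutive cells of $\Gamma(\eps\ell)$ have total size more than $30\eps\ell$.

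Suppose $[u,a]$ or $[b,b']$ contained $60$ consecutive cells. Cut $[u,b']$ into these cells and the two remaining intervals. One remaining interval contains $[a,b']$ or $[u,b]$, so by (P2) its size is at least $\ell-20\eps\ell$. The total size then violates (P3) for $b'$.

Hence there are at most $61$ choices for each of $a$ and $b$, and given these, at most two for each of $i$ and $j$. Witnesses to the left of $u$ are symmetric. With the two orderings, this gives at most $16\cdot61^2<10^5$ proxies.

For the second claim, (P3) shows that the interval between $a$ and $b$ contains fewer than $4/\eps$ cells of $\Gamma(\eps\ell)$, and so at most $4/\eps$ points of that grid. Take $k\ge2$ pairwise crossing proxies, with endpoints $i_1<\dots<i_k<j_1<\dots<j_k$. For each, fix an edge it serves and a witness. Keep only those of even index. Their endpoints differ by at least $2$, so by (P1) the witness points are distinct and appear in the same order.

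Among the kept proxies choose the one whose edge has the smallest length $\ell$. Each of the others has a witness point strictly between the two witness points of this one. These points are distinct and belong to $\Gamma(\eps\ell)$. Thus $\lfloor k/2\rfloor-1\le4/\eps$, and Theorem~\ref{thm:circle} applies.
\end{proof}

\subsection{Edges Without a Proxy}

We keep $\lambda$ fixed. For each integer power of two $r$, let $E_r$ be the set of edges that have no proxy and satisfy $d(e)>1/|E|$ and $r/2<d(e)\le r$. Let $N_r$ be a maximal set of endpoints of these edges with pairwise distances at least $\eps r$. Our goal is the following bound, which does not depend on the number of scales.

\begin{lemma}[Counting]\label{lem:count}
$\sum_rr|N_r|=O(\eps^{-3})\Lambda$.
\end{lemma}

We use two potentials. For $A\subseteq[0,m]$ and $h>0$, let $\Phi_h(A)$ be the infimum of $\sum_U\diam U$ over finite covers of $A$ by subsets $U\subseteq[0,m]$ of diameter at most $h$. For a closed interval $A$, let $\Psi_h(A)$ be the same infimum over ways of cutting $A$ into finitely many closed intervals of diameter at most $h$. We omit $A$ when $A=[0,m]$. Both $\Phi_h$ and $\Psi_h$ are nonincreasing in $h$ and lie in $[0,\Lambda]$. We need three facts.

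\begin{enumerate}
\item[(F1)] \emph{If $A$ is a union of closed intervals at pairwise distances more than $h$, then $\Phi_h(A)$ is at least the sum of their diameters.}

No covering set meets two of the intervals. If $s,t$ attain the diameter of one interval, the $1$-Lipschitz function $d(s,\cdot)$ maps that interval onto $[0,d(s,t)]$. So the sets covering it have total diameter at least $d(s,t)$.

\item[(F2)] \emph{If an interval $A$ is cut into $J_1,\dots,J_k$, then $\sum_i\diam J_i\le\Psi_h(A)+(k-1)h$.}

Refine any partition in the definition of $\Psi_h(A)$ at the $k-1$ cut points. Each point adds at most $h$ to the total diameter. Then use the triangle inequality inside each $J_i$.

\item[(F3)] \emph{If sets $A_i$ are at pairwise distances more than $h$, and $h'\ge h$ is at least every $\diam A_i+2h$, then}
\[ \Phi_h-\Phi_{h'}\ge\sum_i\big(\Phi_h(A_i)-\diam A_i-2h\big). \]
\emph{The same holds for $\Psi$ if the $A_i$ are closed intervals.}

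In any cover or partition of $[0,m]$ at scale $h$, replace the sets meeting $A_i$ by their union. This union has diameter at most $\diam A_i+2h$, and no set is used for two different $i$.
\end{enumerate}

At scale $r$ we always take $h=\eps^2r/128$.

\begin{lemma}\label{lem:tri}
Let $uv\in E_r$. Let $\alpha=[s_-,s_+]$ be the maximal interval containing $u$ on which $d(u,\cdot)\le4r$. Then one of the following holds:
\begin{enumerate}
\item[(a)] $\alpha$ contains $0$ or $m$;
\item[(b)] $\Psi_h(\alpha)\ge\diam\alpha+\eps r$;
\item[(c)] some set $A$, all of whose points are within $4r$ of $u$, has $\Phi_h(A)\ge\diam A+\eps r/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose (a) and (b) fail. Then $d(u,s_\pm)=4r$, and (F2) gives
\[ 8r-h\le\Psi_h(\alpha)<\diam\alpha+\eps r\le8r+\eps r. \]
In particular $\diam\alpha\ge7r$.

First suppose $d(v,t)\ge\eps r$ for all $t\in\alpha$. Follow the curve from $v$ toward $u$ until the distance from $v$ first reaches $\eps r/2$, and let $\beta$ be the interval traversed. Its diameter is between $\eps r/2$ and $\eps r$, and its distance from $\alpha$ is at least $\eps r/2>h$. All of $\beta$ is within $2r$ of $u$, and hence within $6r$ of every point of $\alpha$. So $\diam(\alpha\cup\beta)=\diam\alpha$, and (F1) gives (c) with $A=\alpha\cup\beta$.

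Otherwise some $t\in\alpha$ has $d(v,t)<\eps r<2\eps\ell$, where $\ell=d(u,v)$. We construct a proxy, contradicting $uv\in E_r$. By symmetry assume $t>u$. Let $a$ be the first point of $\Gamma(\eps\ell)$ strictly after $u$, and let $b$ be the last one that is at most $t$. Each of $[u,a]$ and $[b,t]$ lies in one cell, while $d(u,t)>\ell-2\eps\ell>2\eps\ell$. Hence $u<a<b\le t$. Both $a$ and $b$ lie in $\alpha$, so they are split points.

We have $d(u,a)\le\eps\ell$ and $d(v,b)<3\eps\ell$, which gives (P2). By \eqref{eq:nearest}, integers $i,j$ nearest to $a,b$ satisfy (P1). For (P3), cut $[u,b]$ into $J_1,\dots,J_k$ with $k\le8/\eps$. Apply (F2) to these intervals together with $[s_-,u]$ and $[b,s_+]$:
\[ 4r+\sum_q\diam J_q+\big(4r-d(u,b)\big)\le8r+\eps r+(k+1)h. \]
Here $d(u,b)<\ell+3\eps\ell$, $\eps r<2\eps\ell$ and $(k+1)h<\eps\ell$. Passing from diameters to sizes adds at most $\eps/|E|<\eps\ell$ in total. So $\sum_q\sigma(J_q)<(1+7\eps)\ell$.
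\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:count}]
Fix $r$. Let $Y$ be a maximal subset of $N_r$ with pairwise distances at least $20r$. Assign each point of $N_r$ to a nearest $y\in Y$, and let $n_y$ be the number assigned to $y$. Call $y$ \emph{crowded} if $n_y\ge400/\eps$.

For $u\in N_r$, follow the curve from $u$ until the distance from $u$ first reaches $\eps r/4$. This is possible because $u$ is an endpoint of an edge in $E_r$. Let $\beta_u$ be the interval traversed. These intervals have diameter at least $\eps r/4$ and pairwise distances at least $\eps r/2$.

For crowded $y$, let $A_y$ be the union of the $\beta_u$ over the points $u$ assigned to $y$. Then $\diam A_y\le41r$, and (F1) gives
\[ \Phi_h(A_y)-\diam A_y-2h\ge n_y\eps r/4-42r\ge n_y\eps r/8. \]

For uncrowded $y$, apply Lemma~\ref{lem:tri} with $u=y$. At most two such $y$ are in case (a), and they account for at most $800/\eps$ points of $N_r$. Every other one gives a set $A_y$ within $4r$ of $y$ whose term in (F3), for $\Psi$ or for $\Phi$, is at least
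\[ \eps r/4\ge n_y\eps^2r/1600. \]

A point assigned to $y'\ne y$ is at distance at least $10r$ from $y$. Together with the separation of $Y$ and of the $\beta_u$, this shows that all the sets $A_y$ are at pairwise distances more than $h$. Applying (F3) to both potentials with $h'=64r$ yields
\[ \frac{\eps^2r}{1600}\Big(|N_r|-\frac{800}\eps\Big)\le(\Phi_h-\Phi_{64r})+(\Psi_h-\Psi_{64r}). \]
Sum over the scales with $E_r\ne\emptyset$. They satisfy $r<2\Lambda$, so $\sum r\le4\Lambda$. Since $64r/h=2^{13}\eps^{-2}$, the right sides telescope to at most $2\Lambda\log_2(2^{13}\eps^{-2})$. The lemma follows.
\end{proof}

For an absolute constant $C_1$ fixed in the next lemma, define the \emph{budget}
\[ B(S)=12\eps\,G(\delta(S))+C_1\eps^{-3}P(\delta(S)). \]

\begin{lemma}[One distribution]\label{lem:local}
For every $\lambda$ there are a set $F_\lambda\subseteq E$, a proxy $f_\lambda(e)$ for each $e\in F_\lambda$, and a matrix $D_\lambda\succeq0$ with $b_eb_e^\top\preceq D_\lambda$ for all $e\in E\setminus F_\lambda$, such that
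\[ c_\lambda(S):=\one_S^\top D_\lambda\one_S+\sum_{e\in F_\lambda}|\chi_e(S)-\chi_{f_\lambda(e)}(S)| \]
satisfies $\E_\lambda c_\lambda(S)<\E_\lambda B(S)$.
\end{lemma}

\begin{proof}
Let $F_\lambda$ consist of the edges that have a proxy, and choose their proxies arbitrarily. Their cost is bounded by \eqref{eq:proxyerr}.

Fix a scale $r$. For an endpoint $u$ of an edge in $E_r$, choose $u'\in N_r$ with $d(u,u')<\eps r$. For $uv\in E_r$ we have $d(u',v')\le2r$. The vectors $b_{u'v'}$ span a space of dimension at most $|N_r|$. So Lemma~\ref{lem:design} gives a matrix $X_r\succeq0$ that dominates every $b_{u'v'}b_{u'v'}^\top$ and has $\E_\lambda\one_S^\top X_r\one_S\le2r|N_r|$. Put
\[ D_r=3X_r+3\sum_{uv\in E_r}\big(b_{uu'}b_{uu'}^\top+b_{vv'}b_{vv'}^\top\big). \]
Since $b_{uv}=b_{uu'}+b_{u'v'}+b_{v'v}$, we have $b_eb_e^\top\preceq D_r$ for all $e\in E_r$. Moreover,
\[ \E_\lambda\one_S^\top D_r\one_S\le6r|N_r|+12\eps\sum_{e\in E_r}d(e). \]
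Let $D_\lambda$ be $\sum_rD_r$ plus the terms $b_eb_e^\top$ for the edges of length at most $1/|E|$. Those terms cost at most $1\le\Lambda$ in total. Since $\sum_{e\in E}d(e)=\E_\lambda G(\delta(S))$, Lemma~\ref{lem:count} gives the claim for a large enough $C_1$.
\end{proof}

\subsection{Signing the Edges}

\begin{proposition}[All cuts]\label{prop:global}
There are a distribution $\mu$ on $\cS$, a set $F\subseteq E$, a proxy $f(e)$ with respect to $\mu$ for each $e\in F$, and a matrix $D\succeq0$ such that $b_eb_e^\top\preceq2D$ for all $e\in E\setminus F$, and
\[ \one_S^\top D\one_S\le B(S),\qquad\sum_{e\in F}|\chi_e(S)-\chi_{f(e)}(S)|\le2\cdot10^5B(S)\qquad\forall S\in\cS. \]
\end{proposition}

\begin{proof}
For each $\lambda$, let $O_\lambda$ be the set of distributions $\mu$ such that $\E_\mu c_\lambda<\E_\mu B$ and every $f_\lambda(e)$ is a proxy for $e$ with respect to $\mu$. This is an open neighborhood of $\lambda$ in the simplex of distributions. Choose a finite subcover $O_{\lambda_1},\dots,O_{\lambda_k}$ and a continuous partition of unity $\psi_1,\dots,\psi_k$ subordinate to it. Define
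\[ g(\mu)=\sum_i\psi_i(\mu)\,(c_{\lambda_i}-B)\in\mathbb R^{\cS}. \]
Then $g$ is continuous, and $\langle\mu,g(\mu)\rangle<0$ for every $\mu$.

We use the standard Gale--Nikaido argument. Let $g^+$ be the coordinatewise positive part of $g$. By Brouwer's theorem, the map
\[ \mu\mapsto\frac{\mu+g^+(\mu)}{1+\|g^+(\mu)\|_1} \]
has a fixed point $\mu$, and there $g^+(\mu)=\|g^+(\mu)\|_1\,\mu$. If $g^+(\mu)\ne0$, then $g(\mu)$ is positive on the support of $\mu$, contradicting $\langle\mu,g(\mu)\rangle<0$. So, writing $p_i=\psi_i(\mu)$,
\begin{equation}\label{eq:fixed}
\sum_ip_i\,c_{\lambda_i}(S)\le B(S)\qquad\forall S\in\cS.
\end{equation}

Let $D=\sum_ip_iD_{\lambda_i}$, and let $F$ be the set of edges $e$ with $\sum_{i:e\in F_{\lambda_i}}p_i\ge1/2$. If $e\notin F$, then $D\succeq\frac12b_eb_e^\top$. If $e\in F$, every $f_{\lambda_i}(e)$ with $p_i>0$ is a proxy for $e$ with respect to $\mu$. By Lemma~\ref{lem:proxies} there are at most $10^5$ such pairs. So one of them receives total weight at least $1/(2\cdot10^5)$, and we call it $f(e)$. Both inequalities now follow from \eqref{eq:fixed}, since all terms of $c_{\lambda_i}$ are nonnegative.
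\end{proof}

\begin{lemma}[Families without crossings]\label{lem:laminar}
Any finite multiset of pairs in $V$ without crossings has signs $s_f$ with $|\sum_fs_f\chi_f(S)|\le2P(\delta(S))$ for all $S\in\cS$.
\end{lemma}

\begin{proof}
Identify each pair with the set of edges of $P$ between its endpoints. These sets are laminar. Arrange them in a forest by inclusion, with equal sets forming a chain, and add a common root. Identify each pair with the tree edge to its parent, and sign it by the parity of its depth. Every path in this tree then has signed sum at most $2$ in absolute value.

The pairs containing a given edge of $P$ form a path from the root. A pair crosses $S$ exactly when it contains an odd number of the $t=P(\delta(S))\ge1$ edges of $P\cap\delta(S)$. So the pairs crossing $S$ are the symmetric difference of $t$ paths from the root. This is a forest with at most $t+1$ vertices of odd degree. It therefore decomposes into at most $(t+1)/2\le t$ edge-disjoint paths.
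\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:disc}]
Take $F$, $f$ and $D$ from Proposition~\ref{prop:global}. By Lemma~\ref{lem:proxies}, the multiset $\{f(e):e\in F\}$ is a union of $O(\eps^{-2})$ multisets without crossings. Sign each of them by Lemma~\ref{lem:laminar}, and give each $e\in F$ the sign of its own copy of $f(e)$. Then
\[ \Big|\sum_{e\in F}s_e\chi_e(S)\Big|\le O(\eps^{-2})P(\delta(S))+O(B(S))=O(\eps)G(\delta(S))+O(\eps^{-3})P(\delta(S)). \]

For the other edges, let
\[ X=\frac2\eps D+\sum_{e\in E\setminus F}b_eb_e^\top,\qquad u_e=(X^\dagger)^{1/2}b_e. \]
We have $b_eb_e^\top\preceq\eps X$, so $b_e$ is in the range of $X$ and $\|u_e\|^2\le\eps$. Also $\sum_{e\in E\setminus F}u_eu_e^\top\preceq I$. Hence $\|\sum_{e\in E\setminus F}(u_eu_e^\top)^2\|\le\eps$, and Theorem~\ref{thm:kls} gives signs with
\[ \Big|\sum_{e\in E\setminus F}s_e\chi_e(S)\Big|\le4\sqrt\eps\;\one_S^\top X\one_S\le4\sqrt\eps\,\Big(25\,G(\delta(S))+2C_1\eps^{-4}P(\delta(S))\Big). \]
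Adding the two bounds proves \eqref{eq:goal}.
\end{proof}

\end{document}
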